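\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=.9in]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\uxi}{\underline\xi}
\newcommand{\umu}{\underline\mu}
\newcommand{\vm}{\mathrm{vm}}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Survival of branching and annihilating L\'evy flights\\ below the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Particles on $\Z$ jump according to a kernel of order $|z|^{-1-\alpha}$, produce an even number of offspring at rate $\vep$, and annihilate in pairs. The index $\alpha=1$ corresponds to the critical dimension two, and $\alpha>1$ to dimensions below two. Cardy and T\"auber, and for this model Vernon and Howard, predicted that arbitrarily weak branching still leads to survival in a range of dimensions below the critical one. We prove this for all $\alpha$ in an interval $[1,\alpha_0]$ with $\alpha_0>1$. We also show that, as $\vep\downarrow0$, the limiting density vanishes with exponent $1+2(\alpha-1)+o(\alpha-1)$, which confirms the predicted first correction to the mean field exponent. By duality, the one-dimensional Lotka--Volterra model with such a kernel has coexistence arbitrarily close to the voter model, although that voter model clusters at a polynomial rate when $\alpha>1$.

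As in the work of Cox and Perkins on two-dimensional voter model perturbations, growth at low density is produced by triples of random walks that avoid each other. Below the critical dimension this effect can be computed only at times far shorter than those needed for survival. We carry it across the gap by an induction on dyadic time scales.
\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{Branching and annihilating L\'evy flights}

Fix an integer $\Lambda\ge2$ and an index $\alpha\in[1,3/2]$. Let $p$ be a symmetric probability on $\Z\setminus\{0\}$ such that
\begin{equation}\label{p}
\Lambda^{-1}\le |z|^{1+\alpha}p(z)\le\Lambda\quad\text{for all }z\ne0.
\end{equation}
Let $b$ be a probability on the non-empty subsets $B$ of $\Z\setminus\{0\}$ whose cardinality is even and at most $\Lambda$, such that
\begin{equation}\label{b}
b(B)=b(-B)\quad\text{and}\quad \sum_{B\ni z}b(B)\le\Lambda p(z)\text{ for all }z.
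\end{equation}
Every finitely supported symmetric law on non-empty even subsets of $\Z\setminus\{0\}$ qualifies once $\Lambda$ is large. A particle at $x$ jumps to $x+z$ at rate $p(z)$. At rate $\vep b(B)$ it stays where it is and puts one offspring on each site of $x+B$. Two particles on the same site annihilate immediately. We write $Y^A_t$ for the set of occupied sites at time $t$ when the initial set is $A$, and $Y^x_t$ when $A=\{x\}$. The parity of $|Y_t|$ is conserved, so survival is in question only for even initial states. Throughout,
\[\delta=1-1/\alpha.\]
Without branching, two particles avoid each other up to time $t$ with probability of order $1/\log t$ if $\alpha=1$, as in the plane, and of order $t^{-\delta}$ if $\alpha>1$. In this sense the effective dimension is $2/\alpha$.

Branching annihilating random walks were first studied rigorously by Bramson and Gray \cite{BG85}. Sudbury \cite{Sud90} showed that the nearest neighbour model on $\Z$ with two symmetrically placed offspring dies out from even states at every branching rate. Using the renormalization group, Cardy and T\"auber \cite{CT96,CT98} predicted that for even offspring numbers the critical branching rate is zero in dimensions $d\ge2$, and that it \emph{remains zero for a range of $d<2$}, down to a second critical dimension. Vernon and Howard \cite{VH01} used the L\'evy flight model above to realize these non-integer dimensions. Their expansion and simulations indicate a zero critical rate for $\alpha$ close to $1$, and a limiting density of order $\vep^\beta$ with
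\begin{equation}\label{VH}
\beta=1+2(\alpha-1)+O((\alpha-1)^2).
\end{equation}

The rigorous work on weak branching has mostly concerned the dual spin system. This is the process $\xi_t\in\{0,1\}^\Z$ with flip rates
\begin{equation}\label{rates}
c(x,\xi)=c^{\vm}(x,\xi)+\vep\sum_Bb(B)1\{|\xi\cap(x+B)|\text{ is odd}\},
\end{equation}
where $c^{\vm}(x,\xi)=\sum_zp(z)1\{\xi(x+z)\ne\xi(x)\}$ is the voter rate and $\xi$ is identified with its set of $1$'s. The main example is the symmetric Lotka--Volterra model of Neuhauser and Pacala \cite{NP99}; see also \cite{BEM07,SS08}. Coexistence near the voter model was proved for $d\ge3$ by Cox and Perkins \cite{CP07} and for $d=2$ by Cox, Merle and Perkins \cite{CMP}. Cox and Perkins \cite{CP25} treat general monotone cancellative perturbations in the plane. For heavy-tailed kernels, He \cite{He} obtained superprocess limits when $\alpha\le d$. All of these results are at or above the critical dimension. To our knowledge, survival under arbitrarily weak parity preserving branching has not been proved below it.

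\subsection{A survival theorem}

Start $Y$ from product measure with density $1/2$. We will see that $P(0\in Y_t)$ decreases to a limit, which we denote by $\cD(\vep)$. We say that \emph{coexistence holds} for a spin system if it has a translation invariant stationary law under which both types occur infinitely often a.s.

\begin{theorem}\label{t:main}
There is an $\alpha_0=\alpha_0(\Lambda)>1$ with the following property. If $1\le\alpha\le\alpha_0$ and $p,b$ satisfy \eqref{p} and \eqref{b}, then for all sufficiently small $\vep>0$:

\noindent(a) $P(Y^A_t\ne\emptyset\text{ for all }t\ge0)>0$ for every non-empty finite $A$;

\noindent(b) $\cD(\vep)>0$;

\noindent(c) coexistence holds for $\xi$.
\end{theorem}

Let $f_i=\sum_zp(z)1\{\xi(x+z)=i\}$. In the symmetric Lotka--Volterra model with competition parameter $\chi\in(0,1)$, a site $x$ of type $1-i$ flips at rate $f_i(f_{1-i}+\chi f_i)$. This rate equals $\chi c^{\vm}+(1-\chi)f_0f_1$. Let $z,z'$ be independent with law $p$, and let $b$ be the law of $\{z,z'\}$ given $z\ne z'$. Then \eqref{b} holds if $\Lambda\ge4$. After division by $\chi$, the rate is \eqref{rates} with $\vep=(1-\chi)P(z\ne z')/(2\chi)$. This gives the following.

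\begin{corollary}
If $p$ satisfies \eqref{p} with $\Lambda\ge4$ and $1\le\alpha\le\alpha_0(\Lambda)$, then coexistence holds for the symmetric Lotka--Volterra model on $\Z$ for all $\chi<1$ sufficiently close to $1$.
\end{corollary}

\begin{remark}
Theorem~\ref{t:main} establishes that the predicted regime exists. It does not locate the second critical index, for which \cite{VH01} gives the one-loop estimate $3/2$, and our $\alpha_0$ is not explicit. We also make no claim about branching rates that are not small.
\end{remark}

\subsection{Three non-colliding walks and the critical exponent}

Let $X^1,X^2,X^3$ be independent rate one walks with kernel $p$, started at distinct points. Let $\tau$ be the first time two of them meet, and set $Q(t)=P(\tau>t)$. In the plane $Q(t)$ is of order $(\log t)^{-3}$ \cite{CMP,CP25}. The next result is the analogue slightly below the critical dimension.

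\begin{proposition}\label{p:three}
For each $\eta\in(0,1)$ there is an $\omega=\omega(\eta,\Lambda)>0$ such that if $1<\alpha\le1+\omega$, then
\[t^{-(3+\eta)\delta}\le Q(t)\le t^{-(3-\eta)\delta}\quad\text{for all large }t.\]
\end{proposition}

This determines the first order term in \eqref{VH}, for any even number of offspring.

\begin{theorem}\label{t:exp}
For each $\eta>0$ there is an $\omega=\omega(\eta,\Lambda)>0$ such that if $1<\alpha\le1+\omega$ and $b$ has finite support, then for all sufficiently small $\vep>0$,
\[\vep^{1+(2+\eta)(\alpha-1)}\le\cD(\vep)\le\vep^{1+(2-\eta)(\alpha-1)}.\]
\end{theorem}

\subsection{A growth estimate at low density}

The idea we take from \cite{CP25}, which builds on \cite{CMP}, is the following. For a perturbation of the voter model that is symmetric in the two types, the terms involving two dual walks cancel. What remains is a drift in favour of the rare type, proportional to the probability that three walks do not collide. This drift is then fed into a block construction at low density. In \cite{CP25} the drift is computed by comparison with the voter model over time intervals that are shorter than the block time by only a power of a logarithm. For $\alpha>1$ the corresponding ratio is a power of $\vep$, and a single comparison is no longer enough. We use the comparison only at bounded times, and show that the resulting growth nearly doubles whenever time is doubled.

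To state this, let $N_t=|Y^0_t|$ and
\[m(t)=EN_t,\qquad g(t)=m(t)-1,\qquad M(t)=E[N_t(N_t-1)].\]
Call $t$ \emph{dyadic} if $t=2^i$ with $i\in\Z$. Given $\kappa\in(0,1/100]$, call a dyadic $t$ \emph{tame} if
\[\Gamma(t):=\sum_{i\ge0}M(2^{-i}t)\le\kappa.\]
Write $\xi^S_t$ for the spin system started from the set $S$. By duality $E|\xi^S_t|\le m(t)|S|$. Our key estimate is an approximate converse.

\begin{proposition}\label{p:key}
For each $\eta\in(0,1/12]$ there are $\kappa,\omega_0,C_\eta>0$, depending only on $\eta$ and $\Lambda$, such that the following holds if $\alpha\le1+\omega_0$. For small $\vep>0$ there is a largest tame time $T=T(\vep)$, with $T\to\infty$ as $\vep\to0$, and:

\noindent(a) $c\kappa\le g(T)\le\kappa$, where $c=c(\Lambda)>0$;

\noindent(b) for every finite $S$,
\[E|\xi^S_T|\ge m(T)|S|-g(T)\big(\eta|S|+C_\eta|S|^2T^{-1/\alpha}\big);\]

\noindent(c) for some $t_1$ independent of $\vep$, $g(2t)\ge(2-3\eta)g(t)$ for all dyadic $t\in[t_1,T]$.
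\end{proposition}

So sets with far fewer than $T^{1/\alpha}$ points grow in mean. A variance identity will show that fluctuations matter only for sets with $O((\alpha-1)T^{1/\alpha})$ points. When $\alpha$ is close to $1$ there is room between these two sizes for a block construction.

Section~\ref{s:walk} contains the random walk estimates and the proof of Proposition~\ref{p:three}. Section~\ref{s:dual} sets up the duality and proves bounds valid up to a tame time. Theorem~\ref{t:main} is proved in Section~\ref{s:block} assuming Proposition~\ref{p:key}, which is then proved in Section~\ref{s:key}. Theorem~\ref{t:exp} is proved in Section~\ref{s:exp}.

Constants $c,C,C_1,\dots$ depend only on $\Lambda$ unless other dependence is indicated, and $\asymp$ means comparability up to such constants. The thresholds implicit in ``for large $t$'' and ``for small $\vep$'' may depend on $p$, $b$ and all parameters already fixed. We always assume $\vep\Lambda\le1$.

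\section{Non-collision estimates for heavy-tailed walks}\label{s:walk}

By \eqref{p}, $\psi(\theta)=\sum_zp(z)(1-\cos\theta z)\asymp|\theta|^\alpha$ on $[-\pi,\pi]$. Let $\varphi_t$ be the transition function of the difference of two independent walks. Fourier inversion gives
\begin{equation}\label{phi}
\varphi_t(z)\le\varphi_t(0)\asymp(1+t)^{-1/\alpha},\qquad \varphi_t(0)-\varphi_t(z)\le Cz^2t^{-3/\alpha}.
\end{equation}
A single walk $W$ started at $0$ satisfies
\begin{equation}\label{W}
\sup_zP(W_t=z)\le C(1+t)^{-1/\alpha},\qquad P\Big(\sup_{s\le t}|W_s|>R\Big)\le CtR^{-\alpha}.
\end{equation}
Put $G(t)=\int_0^t\varphi_s(0)ds$ and $H(t)=\int_0^t(1+s)^{-1/\alpha}ds$. Then $G\asymp H$ and $t^\delta/H(t)\to\delta$ as $t\to\infty$. By the strong Markov property, for walks started $z$ apart and any $r>0$,
\begin{equation}\label{hit}
\frac1{G(s')}\int_s^{s'}\varphi_u(z)du\le P(\text{they meet during }[s,s'])\le\frac1{G(r)}\int_s^{s'+r}\varphi_u(0)du.
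\end{equation}

\begin{lemma}\label{l:slow}
Let $\vep=0$, let $A$ be a random set of odd cardinality between $3$ and $\Lambda+1$, and put $q(t)=E|Y^A_t|-1$. If $\omega\in(0,c]$ and $\alpha\le1+\omega$, then for all large $t$,
\[q(2t)\ge(1-C\omega)q(t)\quad\text{and}\quad\int_0^{2t}q(s)ds\ge(2-C\omega)\int_0^tq(s)ds.\]
\end{lemma}

\begin{proof}
The function $q$ is non-increasing. At time $t/2$ there are at most $C(|Y^A_{t/2}|-1)$ pairs of particles. By \eqref{hit}, each pair meets during $[t,2t]$ with conditional probability at most $Ct^\delta/H(t)$. So for large $t$,
\begin{equation}\label{qrec}
q(t)-q(2t)\le C_1\omega\,q(t/2).
\end{equation}

Let $R=C_2t^{1/\alpha}$ with $C_2$ large, and take $t$ so large that $A\subset[-R/8,R/8]$ with probability at least $1/2$. With probability at least $cR^{-2\alpha}$, the only moves before time $1$ are one jump with displacement in $[R,2R]$ and a jump of another particle with displacement in $[-2R,-R]$. By \eqref{W}, with conditional probability at least $1/2$ no particle then moves by more than $R/4$ up to time $t$. In that case these two particles survive, and by parity so does a third. Hence $q(t)\ge ct^{-2}$ for large $t$.

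It follows that $q(t)\ge q(t/2)/8$ for arbitrarily large dyadic $t$. For such a $t$, \eqref{qrec} gives $q(2t)\ge(1-8C_1\omega)q(t)\ge q(t)/8$. By induction the same holds at all later dyadic times. Monotonicity then gives the first assertion for all large real $t$. In particular $\int_0^\infty q=\infty$, and the second assertion follows from $\int_0^{2t}q(s)ds=2\int_0^tq(2s)ds$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:three}]
As in Section~2 of \cite{CP25}, we multiply conditional probabilities over geometrically growing times. Constants $K_1,K_2,K$ will be chosen in this order, depending on $\eta$ and $\Lambda$, and then $\omega$ will be taken small. For $1\le u<v\le3K$ and large $s$, \eqref{phi} gives
\begin{equation}\label{Ginc}
\frac{G(vs)-G(us)}{G(s)}\asymp\delta\log(v/u).
\end{equation}
In particular $\gamma(s):=G(Ks)/G(s)-1\asymp\delta\log K$. Conditioning at time $s$ and using \eqref{hit} with $r=Ks$, we get
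\begin{equation}\label{Qlow}
Q(2s)-Q(2Ks)\le3Q(s)(\gamma(s)+C\delta).
\end{equation}
Lemma~\ref{l:slow} applies with $q=2Q$, so here $Q(s)\le(1+C\omega)Q(2s)$.

For a bound in the other direction, note first that by the same lemma $Q(2^{-i}s)\le(3/2)^iQ(s)$ for all $i\ge0$, once $s$ is large. The increments of the walks over $[2^{-i}s,2^{1-i}s]$ are independent of $\{\tau>2^{-i}s\}$. By \eqref{W}, the probability that $\tau>s$ and, for some $i\ge1$, one of these increments exceeds $K_1s^{1/\alpha}/(10i^2)$ is at most
\[CK_1^{-1}Q(s)\sum_{i\ge1}(3/4)^ii^3.\]
So we may fix $K_1$ such that, given $\tau>s$, the three walks are within distance $K_1s^{1/\alpha}$ of each other at time $s$ with probability at least $1-\eta$.

Condition on such a position at time $s$, and measure time from $s$. By \eqref{phi} we may fix $K_2\ge2$ such that $\varphi_u(z)\ge(1-\eta)\varphi_u(0)$ for $u\ge K_2s$ and $|z|\le K_1s^{1/\alpha}$. Let $E_{ij}$ be the event that $X^i$ and $X^j$ meet during $[K_2s,(K-1)s]$. By \eqref{hit} and \eqref{Ginc},
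\[(1-\eta)\frac{\gamma(s)-C\delta\log K_2}{1+\gamma(s)}\le P(E_{ij})\le C\delta\log K.\]
Let $\mathcal L$ be the time that $X^1$ and $X^3$ spend together during $[K_2s,Ks]$. Given the paths of $X^1$ and $X^2$, its mean is at most $Cs^\delta\log K$, by \eqref{W}. Let $F$ be the event that $E_{12}$ and $E_{13}$ both occur and that the first meeting in $E_{12}$ is not later than the first in $E_{13}$. The strong Markov property at the latter time gives
\[G(s)P(F)\le E[\mathcal L;E_{12}]\le Cs^\delta(\log K)P(E_{12}).\]
By symmetry, any two of the events $E_{ij}$ intersect with probability at most $C(\delta\log K)^2$. Bonferroni's inequality now yields
\begin{equation}\label{Qup}
1-\frac{Q(Ks)}{Q(s)}\ge(1-\eta)\Big[3(1-\eta)\frac{\gamma(s)-C\delta\log K_2}{1+\gamma(s)}-C(\delta\log K)^2\Big].
\end{equation}

Choose $K$ with $\log K_2\le\eta\log K$, and then $\omega$ with $\omega\log K$ small compared with $\eta$. Then \eqref{Qlow} and \eqref{Qup} give, for large $s$,
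\[\log\frac{Q(2s)}{Q(2Ks)}\le(3+C\eta)\log\frac{G(Ks)}{G(s)},\qquad \log\frac{Q(s)}{Q(Ks)}\ge(3-C\eta)\log\frac{G(Ks)}{G(s)}.\]
Sum these along a geometric sequence with ratio $K$. Since $\log G(t)\sim\delta\log t$ and $Q$ is monotone, the result follows after renaming $\eta$.
\end{proof}

\section{Duality, influences and mass bounds}\label{s:dual}

\subsection{The cancellative structure}

We use the graphical construction of \cite{Gr79}. At rate $p(z)$ apply the map that replaces $Y$ by $Y\triangle\{x,x+z\}$ if $x\in Y$. At rate $\vep b(B)$ apply the map that replaces $Y$ by $Y\triangle(x+B)$ if $x\in Y$. These maps are linear modulo $2$, so $Y^A_t$ is the symmetric difference of the sets $Y^x_t$, $x\in A$. The transposed maps generate the spin system \eqref{rates}, which is therefore also linear. By time reversal, for fixed $t$,
\begin{equation}\label{dual}
\big(1\{x\in\xi^y_t\}\big)_{x,y}\text{ and }\big(1\{y\in Y^x_t\}\big)_{x,y}\text{ have the same law}.
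\end{equation}
In particular $P(|\xi^S_t\cap A|\text{ is odd})=P(|S\cap Y^A_t|\text{ is odd})$ whenever $S$ or $A$ is finite. Taking $A$ to have product law with density $1/2$ and $S=\{0\}$ shows that
\begin{equation}\label{Dsurv}
\cD(\vep)=\tfrac12P(\xi^0_t\ne\emptyset\text{ for all }t).
\end{equation}

If $|B|$ is even and $|\xi\cap(x+B)|$ is odd, then some site of $x+B$ disagrees with $x$. So \eqref{b} gives
\begin{equation}\label{ccomp}
c^{\vm}\le c\le2c^{\vm}.
\end{equation}
Changing $\xi(x+z)$ alters the perturbation term in \eqref{rates} by at most $\vep\Lambda p(z)\le p(z)$. Hence $\xi$ is monotone. It is also symmetric under exchanging the two types.

Let $\mu_t(x)=P(x\in Y^0_t)=P(x\in\xi^0_t)$. This is an even function with total mass $m(t)$. The set $Y^0_{s+t}$ is contained in the union of the sets descended from the particles of $Y^0_s$. Using Minkowski's inequality for the last bound, we get
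\begin{equation}\label{sub}
\mu_{s+t}\le\mu_s*\mu_t,\qquad m(s+t)\le m(s)m(t),\qquad EN_{s+t}^2\le EN_s^2\,EN_t^2.
\end{equation}
As $N_t$ is odd, $g\le M/3$, $P(N_t\ge3)\le g(t)/2$ and $E[N_t;N_t\ge3]\le3g(t)/2$. Also $EN_t^2=1+g(t)+M(t)$. Comparison with a pure branching process gives $M(t)\le C\vep t$ for $\vep t\le1$, so
\begin{equation}\label{Gsmall}
\Gamma(t)\le C\vep t\quad\text{if }\vep t\le1.
\end{equation}
If $t$ is tame and $s\le t$, the binary expansion of $s$ and \eqref{sub} give
\begin{equation}\label{tame}
EN_s^2\le e^{4\kappa/3}\le1+2\kappa,\qquad g(s)\le2\kappa,\qquad P(N_s\ge3)\le\kappa.
\end{equation}

\begin{lemma}\label{l:spread}
Let $t$ be tame and $s\le t$. Then for $i\ge0$ and $R>0$,
\begin{align}
(\mu_s*\mu_t^{*i})(\{|x|>R\})&\le Cm(t)^i(s+it)R^{-\alpha},\label{tail}\\
\|\mu_s\|_\infty&\le C(1+s)^{-1/\alpha}.\label{sup}
\end{align}
\end{lemma}

\begin{proof}
For a finite even measure $\nu$ put $w(\nu)=\sum_x\nu(x)(1-\cos\theta x)$. Then
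\[w(\nu*\nu')\le\nu(\Z)w(\nu')+\nu'(\Z)w(\nu).\]
By \eqref{b}, $\lim_{s\to0}w(\mu_s)/s\le2\psi(\theta)$, and by \eqref{sub}, $w(\mu_{2s})\le2m(s)w(\mu_s)$. Hence $w(\mu_s)\le2e^\kappa s\psi(\theta)$ for dyadic $s\le t$. Binary expansion extends this to all $s\le t$ with another factor $e^\kappa$. So $w(\mu_s*\mu_t^{*i})\le Cm(t)^i(s+it)|\theta|^\alpha$. Averaging over $\theta\in[0,1/R]$ gives \eqref{tail}.

Let $\sigma_s$ be the time in $[0,s]$ during which $Y^0$ consists of one particle. A jump of a lone particle only translates the configuration. So $Y^0_s$ can be obtained by running the process with these jumps suppressed, and then translating by $W_{\sigma_s}$ for an independent walk $W$. By \eqref{W}, the function $\mu'_s(x)=P(x\in Y^0_s,\ \sigma_s\ge s/2)$ is at most $Cs^{-1/\alpha}$. By \eqref{tame} and Markov's inequality, the total mass of $\mu_s-\mu'_s$ is at most $g(s)+P(\sigma_s<s/2)\le4\kappa\le1/4$. Now \eqref{sub} gives
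\[\|\mu_{2s}\|_\infty\le Cs^{-1/\alpha}+\tfrac14\|\mu_s\|_\infty.\]
Since $2^{1/\alpha}/4\le1/2$ and $\|\mu_s\|_\infty\le1$, \eqref{sup} follows by iteration.
\end{proof}

\subsection{Influences and a variance identity}

Put $u_r(x,S)=P(x\in\xi^S_r)$ and
\[\nabla_yu_r(x,S)=u_r(x,S\cup\{y\})-u_r(x,S\setminus\{y\}).\]
This is non-negative by monotonicity. By duality it equals $E[(-1)^{|(S\setminus\{y\})\cap Y^x_r|};\,y\in Y^x_r]$. Therefore, for all $S$,
\begin{equation}\label{infl}
\umu_r(x-y)\le\nabla_yu_r(x,S)\le\mu_r(x-y),
\end{equation}
where $\umu_r(z)=\big(\mu_r(z)-2P(z\in Y^0_r,\ N_r\ge3)\big)^+$. By \eqref{tame} and \eqref{tail}, we can take $R_r=C_3(1+r)^{1/\alpha}$ with $C_3$ so large that
\begin{equation}\label{inflmass}
\umu_r([-R_r,R_r])\ge1/2\quad\text{whenever $r\le t$ and $t$ is tame}.
\end{equation}
For finite $S$ and any $I\subset\Z$, the process $\sum_{x\in I}u_{t-s}(x,\xi^S_s)$, $s\le t$, is a square integrable martingale. Its predictable square function gives
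\begin{equation}\label{var}
\Var|\xi^S_t\cap I|=\int_0^tE\sum_yc(y,\xi^S_s)\Big(\sum_{x\in I}\nabla_yu_{t-s}(x,\xi^S_s)\Big)^2ds.
\end{equation}
The total flip rate is controlled by
\[\rho(s)=\sum_zp(z)E|Y^{\{0,z\}}_s|.\]
Indeed, by duality and \eqref{ccomp},
\begin{equation}\label{flip}
E\sum_yc(y,\xi^S_s)\le2|S|\rho(s),\qquad E\sum_yc(y,\xi^0_s)\ge\rho(s).
\end{equation}
Note also that $\rho(s+r)\le m(r)\rho(s)$.

\begin{lemma}\label{l:rho}
Let $t$ be tame. Then $\rho(s)\le C/H(s)$ for $s\le t$. If $t\ge C$, then also $\int_0^t\rho(s)ds\ge ct/H(t)$.
\end{lemma}

\begin{proof}
Take $S=\{0\}$ and $I=\{x\}$ in \eqref{var}, and sum over $x$. For $s\le t$ this gives
\begin{equation}\label{ident}
m(s)-\sum_x\mu_s(x)^2=\int_0^sE\sum_yc(y,\xi^0_{s-r})\sum_x\big(\nabla_yu_r(x,\xi^0_{s-r})\big)^2dr.
\end{equation}
The inner sum is at least $c(1+r)^{-1/\alpha}$ by \eqref{infl}, \eqref{inflmass} and Cauchy--Schwarz. Since $\rho(s-r)\ge\rho(s)/2$ and $m(s)\le2$, we get $2\ge c\rho(s)H(s)$.

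The inner sum is at most $C(1+r)^{-1/\alpha}$ by \eqref{sup}. If $t\ge C$ and $s\in[t/2,t]$, the left side of \eqref{ident} is at least $1/2$, again by \eqref{sup}. Integrating over these $s$ gives $t/4\le CH(t)\int_0^t\rho(s)ds$.
\end{proof}

The next bound is where the closeness of $\alpha$ to $1$ enters for $\vep>0$.

\begin{corollary}\label{c:var}
Let $\omega>0$ and $\alpha\le1+\omega$. There is a $t_0=t_0(\alpha,\omega)$ such that for tame $t\ge t_0$, finite $S$, $I\subset\Z$ and $n\ge1$,
\begin{align}
E|\xi^S_s|^2&\le4|S|^2+C\omega t^{1/\alpha}|S|&&\text{for }s\le t,\label{second}\\
\Var|\xi^S_s\cap I|&\le C^n\omega t^{1/\alpha}|S|&&\text{for }s\le nt.\label{varn}
\end{align}
\end{corollary}

\begin{proof}
We have $t^{-1/\alpha}\int_1^tds/H(s)\to\alpha-1$, and $\rho\le4$ on $[0,t]$. So Lemma~\ref{l:rho} gives $\int_0^t\rho\le C\omega t^{1/\alpha}$ for $t\ge t_0$. Moreover $\rho(s+it)\le2^i\rho(s)$, and $m(s)\le2^n$ for $s\le nt$. Use these bounds, \eqref{infl} and \eqref{flip} in \eqref{var}.
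\end{proof}

\section{Comparison with oriented percolation: Proof of Theorem~\ref{t:main}}\label{s:block}

In this section we assume Proposition~\ref{p:key}. For an integer $L$ put
\[I_i=2iL+[-L,L),\qquad\Delta=[-5L,5L].\]
Let $\uxi$ be the spin system with rates $c(x,\xi)1\{x\in\Delta\}$, started from a subset of $\Delta$. We drive $\xi$, $\uxi$ and the translates of $\uxi$ by the same Poisson measures attached to the sites, as in Section~4 of \cite{CP25}. By monotonicity, a killed process started below $\xi$ stays below it. Killed processes in disjoint boxes are independent.

\begin{lemma}\label{l:block}
Let $\epsilon_*>0$. For every sufficiently small $\eta$, depending on $\epsilon_*$ and $\Lambda$, there is an $\omega=\omega(\epsilon_*,\eta,\Lambda)>0$ such that the following holds for $\alpha\le1+\omega$ and small $\vep$. Let $T$ be as in Proposition~\ref{p:key}. There are positive integers $n,L,J$ with $J\le T^{1/\alpha}\le L$ such that if $S\subset I_0$ and $|S|=J$, then
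\[P\big(|\uxi^S_{nT}\cap I_1|\ge J\text{ and }|\uxi^S_{nT}\cap I_{-1}|\ge J\big)\ge1-\epsilon_*.\]
\end{lemma}

\begin{proof}
We choose constants in the order $a$ (small), $A_0$ (large), $\eta$, $\omega$. Write $\mu=\mu_T$, $m=m(T)$ and $g=g(T)$, and set
\[n=\lceil A_0/g\rceil,\qquad L=\lceil(nT/a)^{1/\alpha}\rceil,\qquad J=\lceil\sqrt\omega\,T^{1/\alpha}\rceil.\]
Then $a/4\le nTL^{-\alpha}\le a$, $m^n\ge e^{A_0/2}$ and $ng\le A_0+1$. By Proposition~\ref{p:key}(a), $n$ is bounded in terms of $A_0$, $\eta$ and $\Lambda$. We write $C_*$ for constants depending only on these three quantities. By \eqref{tail},
\begin{equation}\label{tailL}
(\mu_s*\mu^{*i})(\{|x|>L/16\})\le Cam^i\quad\text{for }s\le T,\ i\le n.
\end{equation}
Fix $I\in\{I_1,I_{-1}\}$ and put $\Sigma=(\mu^{*n}*1_S)(I)$.

\smallskip\noindent\emph{Step 1: the linear evolution reaches $I$.} Let $L\le|z|\le4L$. For each $s\le T$, with probability at least $3/4$ the set $Y^0_s$ is a single point of $[-L/16,L/16]$, by \eqref{tame} and \eqref{tailL}. From such a state, jumps with displacement within $L/8$ of $z$ occur at a rate $\lambda_z\asymp L^{-\alpha}$. The probability of such a jump by time $T$ is at least $\lambda_zT(3/4-\lambda_zT)\ge cTL^{-\alpha}$. By the strong Markov property at the first such jump,
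\[\mu([z-L/4,z+L/4])\ge cTL^{-\alpha}.\]
Now take $n$ independent steps with law $\mu/m$, starting from $y\in I_0$, and let $z=\pm5L/2-y$ according to the choice of $I$. Consider the event that one specified step is within $L/4$ of $z$, while all the others have size at most $L$ and their sum has size at most $L/8$. These $n$ events are disjoint, and on each of them the walk ends in $I$. By \eqref{tail}, each has probability at least $cTL^{-\alpha}(1-Ca)$. Therefore
\begin{equation}\label{Sigma}
\Sigma\ge cam^nJ\ge8J,
\end{equation}
where the second inequality fixes $A_0$.

\smallskip\noindent\emph{Step 2: the losses are small.} Let $v_i(x)=P(x\in\uxi^S_{iT})$. Applying Dynkin's formula to $u_{T-s}(x,\uxi^S_{iT+s})$ gives $v_{i+1}=\mu*v_i-e_i-e'_i$, where
\begin{align*}
e_i(x)&=(\mu*v_i)(x)-Eu_T(x,\uxi^S_{iT})\ge0,\\
e'_i(x)&=E\int_0^T\sum_{y\notin\Delta}c(y,\uxi^S_{iT+s})\nabla_yu_{T-s}(x,\uxi^S_{iT+s})ds\ge0.
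\end{align*}
Hence
\begin{equation}\label{vn}
0\le v_n=\mu^{*n}*1_S-\sum_{i<n}\mu^{*(n-1-i)}*(e_i+e'_i).
\end{equation}
By \eqref{varn}, $E|\uxi^S_{iT}|^2\le E|\xi^S_{iT}|^2\le C_*J^2$. So Proposition~\ref{p:key}(b) gives
\[e_i(\Z)\le g(\eta m^iJ+C_*\sqrt\omega J)\le2\eta gm^iJ\]
when $\omega$ is small. The terms $e_i$ thus remove a total mass of at most $2\eta(A_0+1)m^nJ$ in \eqref{vn}. This is at most $a^2m^nJ$ if $\eta$ is small.

Let $\Phi_i=E\int_0^T\sum_{y\notin\Delta}c(y,\uxi^S_{iT+s})ds$. For small $a$ we have $R_T\le L/2$. Then \eqref{infl} and \eqref{inflmass} show that $e'_i$ has mass at least $\Phi_i/2$ on $\{|x|>9L/2\}$. By \eqref{tailL}, $\mu^{*r}*e'_i$ has mass at least $m^r\Phi_i/4$ on $\{|x|>4L\}$ for $r\le n$. Summing \eqref{vn} over this set, and using \eqref{tailL} again, we find
\[\sum_{i<n}m^{n-1-i}\Phi_i\le4(\mu^{*n}*1_S)(\{|x|>4L\})\le Cam^nJ.\]
The distance from $I$ to $\Delta^c$ is at least $2L$. So \eqref{infl} and \eqref{tailL} give $(\mu^{*r}*e'_i)(I)\le Cam^r\Phi_i$. The terms $e'_i$ therefore remove a mass of at most $Ca^2m^nJ$ from $I$. With \eqref{Sigma} we conclude that
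\[(1-Ca)\Sigma\le E|\uxi^S_{nT}\cap I|\le E|\xi^S_{nT}\cap I|\le\Sigma.\]

\smallskip\noindent\emph{Step 3: concentration.} By Markov's inequality, $|\xi^S_{nT}\cap I|-|\uxi^S_{nT}\cap I|$ exceeds $\Sigma/4$ with probability at most $Ca$. By \eqref{varn} and Chebyshev's inequality,
\[P(|\xi^S_{nT}\cap I|\le\Sigma/2)\le C_*\omega T^{1/\alpha}/J\le C_*\sqrt\omega.\]
Outside these two events, $|\uxi^S_{nT}\cap I|\ge\Sigma/4\ge J$. It remains to choose $a$ and $\omega$ so that $Ca$ and $C_*\sqrt\omega$ are both at most $\epsilon_*/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
We use two standard facts. First, independent oriented site percolation on $\{(i,k):i+k\text{ even},\ k\ge0\}$ with parameter close enough to $1$ percolates from the origin with probability at least $0.9$ \cite{Dur95}. Second, a family of $\{0,1\}$-valued variables on $\Z$ with a given finite dependence range, each equal to $1$ with probability at least $1-\epsilon_*$, dominates an i.i.d.\ family whose parameter tends to $1$ as $\epsilon_*\to0$ \cite{LSS}.

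Call $(i,k)$ occupied if $|\xi_{knT}\cap I_i|\ge J$. For an occupied site, start the process killed outside $2iL+\Delta$ from the $J$ leftmost $1$'s in $I_i$. Call the site open if the translated event of Lemma~\ref{l:block} occurs. Call all unoccupied sites open. If $(i,k)$ is occupied and open, then $(i\pm1,k+1)$ are occupied. Given the past, the variables in row $k$ are independent at distances $6$ or more. So for a suitable absolute constant $\epsilon_*$, the open sites dominate a percolation process as above.

Starting from $J$ ones in $I_0$, we see that $\xi$ survives with probability at least $0.9$. Since $\xi^S_t\subset\bigcup_{y\in S}\xi^y_t$, \eqref{Dsurv} gives
\begin{equation}\label{Dlow}
\cD(\vep)\ge0.45/J\ge0.45\,T^{-1/\alpha}.
\end{equation}
This proves (b).

Next start $\xi$ from the alternating configuration, which has $L\ge J$ sites of each type in every $I_i$. Reversing the direction of the percolation shows that $(0,2k)$ is occupied with probability at least $0.9$, for every $k$. (By monotonicity one may first discard the initial $1$'s outside a large finite interval.) The same holds with the types exchanged. So at time $t=2knT$ both types are present in $I_0$ with probability at least $0.8$. By duality,
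\[0.8\le\sum_{x\in I_0}P(\xi_t(x)\ne\xi_t(x+1))\le2L\,P(Y^{\{0,1\}}_t\ne\emptyset).\]
Hence $Y^{\{0,1\}}$ survives with positive probability. Every non-empty finite even set can reach $\{0,1\}$ by jumps, and odd sets never die out. This proves (a).

Finally, start $\xi$ from product measure with density $1/2$. Then $P(|\xi_t\cap A|\text{ is odd})=\frac12P(Y^A_t\ne\emptyset)$ converges for every finite $A$. So $\xi_t$ converges weakly to a translation invariant stationary law, and by (a) this law charges the non-constant configurations. The two constant configurations are traps, so conditioning on their complement preserves stationarity. By translation invariance, the conditioned law has infinitely many sites of each type a.s. This proves (c).
\end{proof}

\section{Proof of Proposition~\ref{p:key}}\label{s:key}

For finite $S$ let $K_S(z)=|S\cap(S+z)|\le|S|$, and define
\[\Pi_t(S)=E\sum_{y,y'\in Y^0_t,\ y\ne y'}K_S(y-y')\le M(t)|S|.\]
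With $n_x=|Y^x_t\cap S|$, translation invariance gives $\Pi_t(S)=\sum_xE[n_x(n_x-1)]$. Since $1\{n_x\text{ is odd}\}\ge n_x-n_x(n_x-1)$, duality yields
\begin{equation}\label{bonf}
E|\xi^S_t|\ge m(t)|S|-\Pi_t(S).
\end{equation}
We must show that $\Pi_t(S)$ is small compared with $g(t)|S|$, even though $g(t)$ may itself be tiny.

\subsection{Separation of two particles}

Set
\[\Psi_t(S)=\sup_{z\ne z'}E\sum_{y\in Y^z_t,\ y'\in Y^{z'}_t,\ y\ne y'}K_S(y-y').\]
Split the pairs in $Y^0_{2t}$ according to whether or not they descend from the same particle of $Y^0_t$. This gives
\begin{equation}\label{Pirec}
\Pi_{2t}(S)\le m(t)\Pi_t(S)+M(t)\Psi_t(S).
\end{equation}

\begin{lemma}\label{l:pair}
Let $\alpha\le1+\omega$ and $\lambda\in(0,1]$, and let $t\ge t_0(\alpha,\omega)\vee\lambda^{-1}$ be tame. Then
\[\Psi_t(S)\le C\big(\kappa+e^{-c/\lambda}+\omega/\lambda\big)|S|+C\lambda^{-1}t^{-1/\alpha}|S|^2.\]
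\end{lemma}

\begin{proof}
Fix $z\ne z'$ and let $P_t=|Y^z_t||Y^{z'}_t|$, an odd integer. By Cauchy--Schwarz and \eqref{tame}, $E[P_t;P_t\ge3]\le\frac32(EN_t^2-1)\le3\kappa$. So the event $\{P_t>1\}$ contributes at most $3\kappa|S|$. The remaining contribution is at most $F_t(z-z')$. Here $F_r(0)=0$, and for $w\ne0$,
\[F_r(w)=E\big[K_S(y-y');\ Y^{\{0,w\}}_r\text{ is a two-point set }\{y,y'\}\big].\]
For $r\le t$, both $Y^0_r$ and $Y^w_r$ are single points except on an event of probability at most $2\kappa$. So by \eqref{dual},
\begin{equation}\label{F}
F_r(w)\le2\kappa|S|+\sum_xP(x\in\xi^S_r,\ x+w\in\xi^S_r).
\end{equation}
Summed over $w$, the last term is $E|\xi^S_r|^2$.

Let $Z=Y^{\{z,z'\}}$ and $R=(\lambda t)^{1/\alpha}$. Let $\sigma$ be the first time that $Z$ has exactly two particles and one of them makes a jump of size at least $R$. In a two-particle state this happens at rate at least $c/(\lambda t)$. By \eqref{tame} and Markov's inequality, $Z$ spends more than time $t/2$ in states with four or more particles with probability at most $4\kappa$. Hence
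\[P(\sigma>t,\ Z_t\ne\emptyset)\le4\kappa+e^{-c/\lambda}.\]
Given the past, the jump at time $\sigma$ has law $p$ conditioned on $\{|w|\ge R\}$. By \eqref{p}, the atoms of this law are at most $C/R$. The strong Markov property and \eqref{F} now give
\[F_t(z-z')\le(6\kappa+e^{-c/\lambda})|S|+\frac CR\sup_{r\le t}E|\xi^S_r|^2.\]
Apply \eqref{second} and $R\ge\lambda t^{1/\alpha}$.
\end{proof}

\subsection{The induction on dyadic times}

We also need to compare $M$ with $g$. Put $\Lambda'=\Lambda+1$, $\phi(k)=((k-\Lambda')^+)^2$ and $h(t)=E\phi(N_t)$. Since $k(k-1)\le\phi(k)+2\Lambda'(k-1)$ for $k\ge1$,
\begin{equation}\label{Mh}
M(t)\le h(t)+2\Lambda'g(t).
\end{equation}
Condition on $Y^0_t$, and let $k=N_t$. If $k=1$, the conditional mean of $\phi(N_{2t})$ is $h(t)$. If $k\ge3$, then $N_{2t}\le k+D$, where $D\ge0$ is a sum of $k$ variables each distributed as $N_t-1$. We have $\phi(k+D)\le\phi(k)+2kD+D^2$, and $2kED+ED^2\le3k^2M(t)$. As $E[N_t^2;N_t\ge3]\le\frac32M(t)$, it follows that
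\begin{equation}\label{hrec}
h(2t)\le2h(t)+5M(t)^2.
\end{equation}

Let $q$ be the function of Lemma~\ref{l:slow} for $A=\{0\}\cup B$, where $B$ has law $b$. Decomposing at the first branching gives $m'(s)=\vep(E|Y^A_s|-m(s))$. For $\vep s\le1$, further branchings change $E|Y^A_s|$ by at most $C\vep s$, and $g(s)\le C\vep s$. Also, $N_s>\Lambda'$ requires at least two branchings. Hence
\begin{equation}\label{first}
\Big|g(s)-\vep\int_0^sq(r)dr\Big|+h(s)\le C(\vep s)^2\quad\text{if }\vep s\le1.
\end{equation}
This is the form that the three-walk drift of \cite{CP25} takes here. When $|B|=2$, $q(r)$ is exactly twice the probability that three walks have not collided.

\begin{proof}[Proof of Proposition~\ref{p:key}]
Consider, for dyadic $s$, the statement
\[(\mathrm I_s)\qquad g(s)\ge(2-3\eta)g(s/2)\quad\text{and}\quad h(s)\le g(s)^{3/2}.\]
Note that $2-3\eta\ge7/4$. We will choose constants in the order $j,\lambda,\kappa,\omega_0$, depending only on $\eta$ and $\Lambda$, and then a large dyadic $t_1\ge t_0(\alpha,\omega_0)\vee\lambda^{-1}$.

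If $\omega_0$ is small and $t_1$ is large, Lemma~\ref{l:slow} gives $\int_0^sq\ge(2-\eta)\int_0^{s/2}q>0$ for all $s\ge t_1$. So for small $\vep$, \eqref{first} shows that $(\mathrm I_s)$ holds for $s=t_1,2t_1,\dots,2^jt_1$. By \eqref{Gsmall}, these times are tame for small $\vep$.

Suppose now that $t\ge2^jt_1$ is tame and that $(\mathrm I_s)$ holds for all dyadic $s\in[t_1,t]$. By \eqref{Mh},
\begin{equation}\label{Mgeo}
M(2^{-i}t)\le Cg(2^{-i}t)\le C(4/7)^ig(t)\quad\text{for }0\le i\le j.
\end{equation}
Iterate \eqref{Pirec} $j$ times. The product of the factors $m(2^{-i}t)$ is at most $e^\kappa\le2$. Using \eqref{Mgeo} and Lemma~\ref{l:pair}, we obtain
\begin{align*}
\Pi_t(S)&\le2M(2^{-j}t)|S|+2\sum_{i=1}^jM(2^{-i}t)\Psi_{2^{-i}t}(S)\\
&\le C_4g(t)\Big[\big((4/7)^j+e^{-c/\lambda}+\kappa+\omega_0/\lambda\big)|S|+2^j\lambda^{-1}t^{-1/\alpha}|S|^2\Big].
\end{align*}
Choose $j,\lambda,\kappa,\omega_0$ so that each of the four terms in the inner parentheses is at most $\eta/(4C_4)$. With $C_\eta=C_42^j/\lambda$ we then have
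\begin{equation}\label{Pi}
\Pi_t(S)\le g(t)\big(\eta|S|+C_\eta t^{-1/\alpha}|S|^2\big)\quad\text{for all finite }S.
\end{equation}

Apply \eqref{bonf} and \eqref{Pi} to the random set $S=\xi^0_t$. By the Markov property and \eqref{second},
\[m(2t)\ge m(t)^2-g(t)\big(2\eta+C_\eta(4t^{-1/\alpha}+C\omega_0)\big).\]
Decrease $\omega_0$ and increase $t_1$ so that $C_\eta(4t_1^{-1/\alpha}+C\omega_0)\le\eta$. Then $g(2t)\ge(2-3\eta)g(t)$. Moreover, if $\kappa$ is small, \eqref{hrec} and \eqref{Mgeo} give
\[h(2t)\le(2+C\sqrt\kappa)g(t)^{3/2}\le(7/4)^{3/2}g(t)^{3/2}\le g(2t)^{3/2}.\]
Thus $(\mathrm I_{2t})$ holds.

So $g$ grows geometrically along the tame times. Since $g\le\kappa$ at these times, there is a largest one, $T$, and $T\to\infty$ as $\vep\to0$ by \eqref{Gsmall}. The induction gives (c), and \eqref{bonf} and \eqref{Pi} at time $T$ give (b). Finally, $(\mathrm I_s)$ holds for all dyadic $s\in[t_1,2T]$, and $g(2T)\le m(T)^2-1\le3g(T)$. So by \eqref{Mh} and \eqref{Gsmall}, for small $\vep$,
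\[\kappa<\Gamma(2T)\le\Gamma(t_1)+Cg(2T)\le\kappa/2+Cg(T).\]
This proves (a).
\end{proof}

\section{Proof of Theorem~\ref{t:exp}}\label{s:exp}

Assume $\alpha>1$. We first complement \eqref{Dlow} with an upper bound. The device of pairing particles within blocks goes back to Bramson and Griffeath \cite{BG80}.

\begin{lemma}\label{l:Dup}
If $t\ge C$ is tame and $g(t)\le c\delta$, then $\cD(\vep)\le C\delta^{-1}t^{-1/\alpha}$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil t^{1/\alpha}\rceil$ and $O(x,x')=E|Y^x_t\cap Y^{x'}_t|$. Let $A$ be a set of $k$ points in an interval of $\ell$ sites. By \eqref{dual}, \eqref{var}, \eqref{infl}, \eqref{flip} and translation invariance,
\[\sum_{x,x'\in A}O(x,x')=\sum_yE|\xi^y_t\cap A|^2\ge\sum_y\Var|\xi^y_t\cap A|\ge\int_0^t\rho(s)\sum_w\Big(\sum_{x\in A}\umu_{t-s}(x-w)\Big)^2ds.\]
By \eqref{inflmass} and Cauchy--Schwarz, the sum over $w$ is at least $ck^2/\ell$. Since $H(t)\le(1+t)^\delta/\delta$, Lemma~\ref{l:rho} shows that the right side is at least $\gamma k^2$, with $\gamma=c_1\delta\le1$. The diagonal terms equal $m(t)\le2$. So for $k\ge2$, the average of $O(x,x')$ over distinct $x,x'\in A$ is at least $(\gamma-2/k)^+$.

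Choose a uniformly random maximal matching of $A$. By linearity, $|Y^A_t|$ is at most the sum of $|Y^{\{x,x'\}}_t|$ over the matched pairs, plus $|Y^x_t|$ if a point $x$ is left unmatched. As $E|Y^{\{x,x'\}}_t|=2m(t)-2O(x,x')$,
\[E|Y^A_t|\le m(t)k-(k-1)(\gamma-2/k)^+\le(m(t)-\gamma)k+3.\]
The final bound also holds for $k\le1$.

Now let $Y$ start from a translation invariant law with density $d$, and cut $\Z$ into intervals of $\ell$ sites. Summing the last bound over the intervals, and using translation invariance, shows that the density at time $t$ is at most $(m(t)-\gamma)d+3/\ell$. Apply this at the times $it$ to the process started from product measure, and let $i\to\infty$. We get $(\gamma-g(t))\cD(\vep)\le3/\ell$, which proves the lemma when $g(t)\le\gamma/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exp}]
Take $\eta$ small enough for Lemma~\ref{l:block} with the $\epsilon_*$ of Section~\ref{s:block}. Take $\omega\le\eta\wedge\frac1{20}$ small enough for that lemma and for Propositions~\ref{p:three} and \ref{p:key}. Below, the constants implicit in $O(\eta)$ and $O(\eta\delta)$ depend only on $\Lambda$, while $O(1)$ denotes a quantity that stays bounded as $\vep\to0$.

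By Proposition~\ref{p:key}(c), Lemma~\ref{l:Dup} applies to $t=2^{-i}T$ for some $i$ independent of $\vep$. Together with \eqref{Dlow}, this gives
\begin{equation}\label{DT}
\log(1/\cD(\vep))=(1-\delta)\log T+O(1).
\end{equation}

It remains to estimate $T$. Consider the system without branching started from $\{0\}\cup B$, where $B$ ranges over the finite support of $b$. With positive probability it consists of three given particles at time $1$. Conversely, it can have three or more particles at time $s$ only if some three of the coalescing walks started from $\{0\}\cup B$ have not met. So Proposition~\ref{p:three} gives
\[\log\int_0^sq(r)dr=(1-(3+O(\eta))\delta)\log s\quad\text{for large }s.\]
Let $s_0$ be the largest dyadic time not exceeding $\vep^{-1+10\delta}$. For small $\vep$ it is tame by \eqref{Gsmall}, and $s_0\ge t_1$. At $s=s_0$ the error in \eqref{first} is at most $C\vep^{20\delta}$, while the main term is at least $\vep^{14\delta}$. Therefore
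\begin{equation}\label{gs0}
\log\frac{s_0}{g(s_0)}=\log\frac1\vep+(3+O(\eta))\delta\log s_0+O(1),\qquad\log\frac1{g(s_0)}\le14\delta\log\frac1\vep+O(1).
\end{equation}

Write $T=2^is_0$. Proposition~\ref{p:key}(c), and the bound $g(2s)\le2g(s)(1+g(s)/2)$ from \eqref{sub}, give
\[(2-3\eta)^ig(s_0)\le g(T)\le e^\kappa2^ig(s_0).\]
By Proposition~\ref{p:key}(a), it follows that $\log(T/s_0)=(1+O(\eta))\log(1/g(s_0))+O(1)$. Combining this with \eqref{gs0} and $\delta\le\eta$, we obtain
\[\log T=(1+3\delta+O(\eta\delta))\log(1/\vep)+O(1).\]
Substitution in \eqref{DT} gives
\[\log(1/\cD(\vep))=(1+2\delta+O(\eta\delta))\log(1/\vep)+O(1).\]
Since $\delta=(\alpha-1)(1+O(\eta))$ and $\eta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\end{document}
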